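\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\HH}{\mathbb H}\newcommand{\TT}{\mathbb T}
\newcommand{\Qb}{\overline{\mathbb Q}}\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}\newcommand{\p}{\mathfrak p}
\newcommand{\pb}{{\bar{\mathfrak p}}}\newcommand{\N}{\mathrm N}
\newcommand{\bs}{\mathbf s}\newcommand{\bc}{\mathbf c}\newcommand{\bz}{\mathbf z}
\newcommand{\bL}{\mathbf L}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Orb}{Orb}\DeclareMathOperator{\lk}{lk}
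\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title[A $p$-adic Gross--Zagier formula for Bianchi Stark--Heegner points]
{A $p$-adic Gross--Zagier formula for Stark--Heegner points over imaginary quadratic fields -- Beyond base change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a modular elliptic curve over an imaginary quadratic field $F$, ordinary at a split prime $p$. We prove a $p$-adic Gross--Zagier formula for Trifkovi\'c's Stark--Heegner points on $E$. It holds for every ring class character, and $E$ need not be a base change from $\Q$. The main step is a Waldspurger formula on the Bianchi Hida family through $E$, whose proof uses linking numbers in place of classical points. Granting the equality of automorphic and Tate periods, it follows that the $p$-adic Birch and Swinnerton-Dyer conjecture makes these points $\Qb$-linear combinations of global points, and that one divisibility in the main conjecture makes them restrictions of global Selmer classes.
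\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Heegner points are useful for two reasons: they are algebraic, and formulas of Gross--Zagier type tie them to $L$-functions. Darmon's Stark--Heegner points \cite{Dar01} are $p$-adic points that are expected to share both properties. Trifkovi\'c \cite{Tri06} constructed such points on elliptic curves over an imaginary quadratic field $F$, and Venkat and Williams \cite{VW21} extended the construction to Bianchi forms of higher weight. For a general curve over $F$ no construction of Heegner points is known, so these points are the natural candidates to account for a sign $-1$ in the functional equation.

Venkat \cite{Ven21} proved, under certain hypotheses, that the class attached to the trivial character is global when the Bianchi form is a base change from $\Q$. Following Bertolini and Darmon \cite{BD09}, he interpolates Waldspurger's formula over the classical points of a $p$-adic family and then differentiates. For a form that is neither of CM type nor a twist of a base change, the family is expected to have only finitely many classical points \cite{CM09}. There is then nothing to interpolate, and the link with $L$-values is lost; see \cite[\S7]{Ven21}.

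In this article we prove Waldspurger's formula on the whole family, however few classical points it has. We deduce a formula for the Stark--Heegner points in terms of the usual $p$-adic $L$-function of $E$.

\subsection{Set--up}
Let $p\ge5$ be a prime that splits in $F$ as $\p\pb$. Fix $\Qb_p\cong\C$, and let $L/\Q_p$ be a large finite extension with ring of integers $\cO$. Let $E/F$ be an elliptic curve of conductor $\p\mathcal M$, with multiplicative reduction at $\p$ and good ordinary reduction at $\pb$. We assume that $E$ is modular (see \cite{CN23,OAI26}), and write $\pi$ for the corresponding cuspidal representation of $\mathrm{PGL}_2(\A_F)$. The class number of $F$ is arbitrary.

Let $K/F$ be a quadratic extension, unramified at $\pb$, with involution $\sigma$, norm $\N$ and character $\eta$. We impose the Stark--Heegner hypothesis:
\begin{itemize}
\item $\p$ is inert in $K$;
\item every prime dividing $\mathcal M$ splits in $K$.
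\end{itemize}
Let $T$ be the torus $K^\times/F^\times$ over $F$. A \emph{ring class character} is a character of finite order of $T(F)\backslash T(\A_F)$. If $\chi$ is such a character and is unramified at $\p$, then $L(E/K,\chi,s)$ has sign $-1$, and there is a \emph{Stark--Heegner point}
\[
J_\chi\in (K_\p^\times\widehat\otimes L)/Lq ,
\]
which we define up to $\Qb^\times$ in \S\ref{sec:review}. Here $q\in F_\p^\times\widehat\otimes L$ is the automorphic period. Trifkovi\'c conjectures that $q$ is proportional to the Tate period $q_E$, so that $J_\chi\in E(K_\p)\widehat\otimes L$, and that $J_\chi$ is global.

Let $\cG\cong\Z_p^3$ be the Galois group of the compositum of the $\Z_p$-extensions of $K$. The $p$-adic $L$-function $L_p(E/K,\chi\Psi)$ is a bounded analytic function of the character $\Psi$ of $\cG$, and it interpolates the values $L(E/K,\chi\Psi,1)$; see \S\ref{sec:Lp}. For $\psi\in\Hom(\cG,L)$ we write $\psi_\p\in\Hom(K_\p^\times,L)$ for the local component.

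\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $\chi$ be a ring class character unramified at $\p$. Then $L_p(E/K,\chi\Psi)$ vanishes to order at least two at $\Psi=1$, and there is $C_\chi\in\Qb^\times$ such that
\[
\frac{d^2}{ds^2}L_p\bigl(E/K,\chi\exp(s\psi)\bigr)\Big|_{s=0}
=C_\chi\,\psi_\p(J_\chi)\,\psi_\p(J_{\chi^{-1}})
\]
for all $\psi\in\Hom(\cG,L)$ with $\psi_\p(q)=0$.
\end{theorem}

Every linear form on the plane $(K_\p^\times\widehat\otimes L)/Lq$ occurs as such a $\psi_\p$ (Lemma \ref{lem:local}), and $J_{\chi^{-1}}$ is a $\Qb^\times$-multiple of $\sigma J_\chi$. So the complex values $L(E/K,\chi\Psi,1)$ determine the point $J_\chi$, up to $\Qb^\times$ and the action of $\sigma$. This reduces the global nature of $J_\chi$ to standard conjectures in which Stark--Heegner points do not appear. Let $H/K$ be the field cut out by $\chi$.

\begin{corollary}\label{cor:main}
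Let $\chi$ be as above, and assume that $Lq=Lq_E$.
\begin{itemize}
\item[(i)] Suppose that, in the local ring at $\Psi=1$, the determinant of the ordinary Selmer complex of $V_p(E)\otimes\chi\Psi$ divides $L_p(E/K,\chi\Psi)$. If $J_\chi\ne0$, then the $\chi$-part of $\mathrm{Sel}(H,V_p(E))\otimes L$ has dimension one, and $J_\chi$ is the restriction at $\p$ of a class in its $\chi$- or $\chi^{-1}$-part.
\item[(ii)] Suppose that the $p$-adic Birch and Swinnerton-Dyer formula holds for $(E/K,\chi)$ up to a factor in $\Qb^\times$. Then $J_\chi$ lies in the image of $E(H)\otimes\Qb$.
\end{itemize}
\end{corollary}

The hypotheses are spelled out in \S\ref{sec:proof}. They remain open in general, and we prove no unconditional case of Trifkovi\'c's conjecture here. Theorem \ref{thm:main} itself is unconditional.

We deduce Theorem \ref{thm:main} from a result on families. Let $R\cong L[[X_\p,X_\pb]]$ be the completed local ring of the Bianchi weight space at weight two. The Hida family through $\pi$ has local ring $R/(\Delta)$ for some $\Delta\ne0$, and it carries toric periods $\theta(\chi)\in R/(\Delta)$. The Hida family through the base change $\Pi$ of $\pi$ to $K$, restricted to the weights that come from $F$, has local ring $R/I$. It carries modular symbols $\bL(\chi)\in R/I$.

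\begin{theorem}\label{thm:family}
We have $I\subset(\Delta)$. The map $R/I\to R/(\Delta)$ is base change: it sends $T_w$ to $T_v$ for $w$ above a good split prime $v$, and the $U$-operator at $\p$ to $U_\p^2$. For every ring class character $\chi$ there is $c_\chi\in R^\times$, with $c_\chi(0)\in\Qb^\times$, such that
\[
\bL(\chi\nu)=c_\chi\,\theta(\chi\nu)\,\theta(\chi^{-1}\nu^{-1})\qquad\text{in }R/(\Delta)
\]
for all ring class characters $\nu$ that factor through $\cG$.
\end{theorem}

The idea of the proof is as follows. The Bianchi family is a torsion module over the weight space, so it carries a linking form. The right-hand side above is a linking number of closed geodesics in a Bianchi threefold. The left-hand side is a linking number, in the six-dimensional locally symmetric space for $\mathrm{PGL}_2/K$, between a modular symbol and an immersed Bianchi threefold. The heat equation expands both numbers as sums over double cosets, and the two sums agree term by term, by the matching of orbital integrals in Jacquet's relative trace formula \cite{Jac87,JC01}. We do this at each level $p^n$ and pass to the limit.

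\subsection{Comparison with earlier work}
The point $J_\chi$ has two components, according to the action of $\sigma$. The $(-1)$-component is known to be a derivative of an anticyclotomic $p$-adic $L$-function over any number field; see \cite[Theorem A]{FG23}. That derivative does not see the $(+1)$-component. The latter was related to $L$-values through Hida families by Bertolini--Darmon \cite{BD09} over $\Q$, by Hern\'andez--Molina \cite{HM22} over totally real fields, and by Venkat \cite{Ven21} for base-change Bianchi forms and unramified $\chi$. In all these cases classical points are dense. Such formulas are the starting point of the results on globality in \cite{BD09,DR22,Ven21}.

Several ideas below are borrowed. Proposition \ref{prop:derivative} adapts the computation of \cite{BD09}. The exchange of a weight derivative for a derivative along twists goes back to Greenberg--Stevens \cite{GS93} and, in rank one, to Venerucci \cite{Vr16}. The operator that removes constant terms in \S\ref{ss:heat} is a variant of that of Lindenstrauss--Venkatesh \cite{LV07}. Linking forms and linking numbers in arithmetic hyperbolic threefolds are studied in \cite{CV19,Chr24}.

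\section{Review of Stark--Heegner points}\label{sec:review}

Put $G=\mathrm{PGL}_2/F$, $d(y)=\left(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\right)$ and $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. Choose $\omega\in K$ with $\cO_{K,p}=\cO_{F,p}[\omega]$, and identify $F^2$ with $K$ by $e_1=\omega$, $e_2=1$. This embeds $T$ in $G$, and $\sigma$ becomes an element $j\in G(F)$. A superscript $+$ on a subgroup of $G(F_\p)$ denotes the elements whose determinant has even valuation.

A point $\tau$ of $\mathcal H_\p=\mathbb P^1(K_\p)\setminus\mathbb P^1(F_\p)$ is an $F_\p$-linear isomorphism $\ell_\tau:F_\p^2\to K_\p$, taken up to $K_\p^\times$. Our identification gives a point $\tau_0$ fixed by $T(F_\p)$.

Let $\pi^\p$ be the $\Qb$-model of the finite part of $\pi$ away from $\p$. As $\pi_\p$ is an unramified twist of the Steinberg representation, the modular symbol of $f\in\pi^\p$ gives bounded measures $m_f(r,s;g)$ of total mass zero on $\mathbb P^1(F_\p)$, for $r,s\in\mathbb P^1(F)$ and $g\in G(\A_f^\p)$. They are additive in the path $(r,s)$ and $G(F)^+$-equivariant.

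\begin{definition}
Let $\lambda\in\Hom(K_\p^\times,L)$. A \emph{semidefinite integral} for $(f,\lambda)$ is a function $I^\lambda_f(\tau;r,s;g)$ that is $G(F)^+$-invariant, additive in $(r,s)$, smooth in $g$ with the Hecke eigenvalues of $\pi$, and satisfies
\[
I^\lambda_f(\tau_2;r,s;g)-I^\lambda_f(\tau_1;r,s;g)=\int\lambda(\ell_{\tau_2}/\ell_{\tau_1})\,dm_f(r,s;g).
\]
\end{definition}

It is unique if it exists, because $\pi$ does not occur at levels prime to $\p$. There is $q\in F_\p^\times\widehat\otimes L$, with $\ord_\p(q)\ne0$, such that for $f\neq0$ it exists exactly when $\lambda(q)=0$; see \cite{Tri06}, \cite[\S3]{VW21} and, for the adelic formulation, \cite{GMM20}. If $\lambda$ vanishes on $F_\p^\times$, then $I_f^\lambda(\tau)=\int\lambda(\ell_\tau)\,dm_f$.

Let $\chi$ be a ring class character unramified at $\p$, so that $\chi_\p=1$. Let $V\subset T(\A_f^\p)$ be a small open compact subgroup, and let $\varepsilon$ generate $T(F)\cap V$, compatibly with a fixed orientation. The expression
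\begin{equation}\label{eq:SH}
\mathrm{vol}(V)\sum_{a\in T(F)\backslash T(\A_f^\p)/V}\chi(a)\,I_f^\lambda(\tau_0;r,\varepsilon r;a)
\end{equation}
is a $(T(\A_f^\p),\chi^{-1})$-equivariant linear form in $f$. The space of such forms is a line \cite{Wal85}; let $\ell_\chi$ be a $\Qb$-rational generator.

\begin{definition}
The point $J_\chi$ is defined by the condition that \eqref{eq:SH} equals $\lambda(J_\chi)\ell_\chi(f)$ for all $f$ and all $\lambda$ with $\lambda(q)=0$.
\end{definition}

The $\chi$-weighted sums of Trifkovi\'c's points are the values of \eqref{eq:SH} on translates of the new vector. Conjugation by $j$ inverts $T$ and sends $\tau_0$ to $\sigma\tau_0$. Hence
\begin{equation}\label{eq:sigma}
J_{\chi^{-1}}\in\Qb^\times\cdot\sigma J_\chi .
\end{equation}

\section{Families of Bianchi modular forms and families of cycles}

\subsection{Hida theory}
Let $G'=\mathrm{Res}_{K/F}\mathrm{PGL}_2$, and let $\HH$ be hyperbolic three-space. For $v\nmid p$ let $U'_v\subset G'(F_v)$ be the group $\Gamma_0(\mathcal M)$, and let $U_v\subset G(F_v)$ be the kernel of $\eta_v\circ\det$ on $\Gamma_0(\mathcal M)$. At $p$ take the matrices $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma_0(p^n)$ with $a/d\equiv1$ modulo $p^n$ for $G$, and with $\N(a/d)\equiv1$ modulo $p^n$ for $G'$. This defines levels $U(n)$, $U'(n)$ and orbifolds
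\[
X_n=G(F)\backslash \HH\times G(\A_f)/U(n),\qquad Y_n=G'(F)\backslash \HH^2\times G'(\A_f)/U'(n).
\]
Their isotropy groups have order prime to $p$, since $p\geq5$ is unramified in $K$. Chains are taken in the Borel--Serre compactifications, and are products near the boundary.

A cusp of $Y_n$ is represented by a line $\ell\subset K^2$ and an element $g\in G'(\A_f)$. Let $\partial^+$ be the part of the boundary where $g_p^{-1}\ell$ is congruent modulo $p$ to the line spanned by $e_1$.

The algebra $\Lambda=\cO[[\cO_{F,p}^\times]]$ acts on chains through $\Lambda_n=\cO[(\cO_F/p^n)^\times]$. Right translation by $d(u)$ is $[u]$ on $X_n$, and is $[\N u]$ on $Y_n$. For $v\in\{\p,\pb\}$ the correspondence $g\mapsto\sum_{x\bmod p}g\,n(x)d(p)$ at $v$ defines operators $U_v$ on $X_n$ and $U'_v$ on $Y_n$. We put $U_p=U_\p U_\pb$ and $U'_p=U'_\p U'_\pb$. Let $\TT$ be the polynomial $\Lambda$-algebra on the $T_w$, for the good primes $w$ of $K$ that are split over $F$. The algebra $\TT[U'_\p,U'_\pb]$ acts on the pair $(Y_n,\partial^+)$. We let it act on $X_n$ by
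\[
T_w\mapsto T_v\quad(w\mid v),\qquad U'_v\mapsto U_v^2 .
\]

We use the following form of Hida theory (\cite{Hid94a}, \cite[\S6]{KT17}). There are perfect complexes $C$ and $C'$ of $\Lambda$-modules, with Hecke actions in the derived category, whose base changes to $\Lambda_n$ are the ordinary parts of the chain complexes of $X_n$ and $(Y_n,\partial^+)$. Their fibres at dominant algebraic weights compute ordinary homology with the corresponding coefficients. The same holds for Borel--Moore and boundary homology. Poincar\'e duality, twisted as in \cite{Oht95} by $U_p^n$ followed by the Atkin--Lehner involution of level $p^n$, identifies the Borel--Moore complex of the $X_n$ with $\Hom_\Lambda(C,\Lambda)[3]$.

Let $R$ be the completed local ring of $\Lambda$ at the trivial character, with maximal ideal $\mathfrak m$. Let $C_\pi$ and $C'_\Pi$ be the summands of $C\otimes R$ and $C'\otimes R$ attached to $\pi$ and $\Pi$. By strong multiplicity one, the eigensystem of $\TT$ on $\Pi$ cuts out $C'_\Pi$ from $C'\otimes R$, and cuts out $C_\pi\oplus C_{\pi\otimes\eta}$ from $C\otimes R$.

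\begin{proposition}\label{prop:hida}
The complex $C_\pi$ is $R\xrightarrow{\Delta}R$ in degrees $2,1$, where $\Delta\in\mathfrak m$ is not divisible by $X_\p$. The complex $C'_\Pi$ lies in degrees $2,3,4$, its homology is torsion, and $H_2(C'_\Pi)\cong R/I$ is cyclic.
\end{proposition}

\begin{proof}
Both $\pi$ and $\Pi$ are cuspidal, so their eigensystems do not occur in the boundary. Thus it does not matter which cusps we allow. Modulo $\mathfrak m$ the homology is that of the ordinary $p$-stabilised newform, of dimensions $1,1$ for $\pi$ and $1,2,1$ for $\Pi$. This gives the shape of the minimal complexes.

There is no cuspidal cohomology, over $F$ or over $K$, at an algebraic weight whose components at $\p$ and $\pb$ differ. So the homology at all such weights is killed by a fixed Hecke operator that is non-zero at $\Pi$. These weights are Zariski dense in the weight space, and also in the line $X_\p=0$. The remaining assertions follow.
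\end{proof}

We choose the isomorphisms $H_1(C_\pi)\cong R/(\Delta)$ and $H_2(C'_\Pi)\cong R/I$ to be $\Qb$-rational modulo $\mathfrak m$.

\subsection{Cycles}\label{ss:cycles}
Let $\gamma_T\subset\HH$ be the oriented axis of $T$. Let $\phi$ be a function on $G(\A_f)/U(n)$, compactly supported modulo $T(\A_f)$, with $\phi(ag)=\chi(a)\phi(g)$ for $a\in T(\A_f)$. It defines a compact $1$-cycle on $X_n$, whose pull-back to $\HH\times\{g\}$ is
\[
\sum_{\gamma\in T(F)\backslash G(F)}\phi(\gamma g)\,\gamma^{-1}\gamma_T .
\]
In the same way the torus $A=\{d(a)\}\subset G'$ and the flat $\{0,\infty\}^2\subset\HH^2$ give Borel--Moore $2$-cycles on $Y_n$. At each place we write $[g]$ for the equivariant function that is supported on the double coset of $g$ and has value $1$ at $g$.

Let $\chi$ be any ring class character. For $v\nmid p$ we use functions $[g_v]$, chosen as follows.
\begin{itemize}
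\item On $G'$ take $g_v=n(\varpi^{-c})$, where $\varpi^c$ generates the conductor of $\chi_v$.
\item On $G$ with $v$ split, conjugate $T$ to the diagonal torus and do the same.
\item On $G$ with $v$ non-split, choose $g_v$ so that the toric functional for $\chi_v$ is non-zero on the $g_v$-translate of the spherical vector. Take $g_v=1$ for almost all $v$. By complex conjugation the same $g_v$ works for $\chi_v^{-1}$.
\end{itemize}

At $p$ we use $[d(y)]$ on $G$ and $[n(1)d(y)]$ on $G'$. Here $y$ is a unit times $(p^{m_\p},p^{m_\pb})$, and the $m_v$ are at least $n$ and at least the exponent of the conductor of $\chi$. Call the resulting cycles $\bc(y)$ and $\bs(y)$. The boundary of $\bs(y)$ lies in $\partial^+$.

In both cases the stabiliser in the torus of the base coset is the principal congruence subgroup of level $p^{m_v}$. It permutes transitively the cosets that define the $U$-operator. So that operator raises $m_v$ by one, and the cycles are compatible under push-forward in $n$. We obtain classes
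\[
\Theta(\chi)=\varprojlim U_p^{-m}e_{\rm ord}\,\bc(p^m)\in H_1(C),\qquad
S(\chi)=\varprojlim U_p'^{-m}e_{\rm ord}\,\bs(p^m)\in H_2(C').
\]
Their images in $R/(\Delta)$ and $R/I$ are, by definition, $\theta(\chi)$ and $\bL(\chi)$. Group ring coefficients show that $S(\chi\Psi)$ is the integral of $\Psi$ against a measure on $\cG$. Likewise $\Theta(\chi\nu)$ is given by a measure on the anticyclotomic quotient of $\cG$.

Modulo $\mathfrak m$, the element $\theta(\chi)$ is the toric period of $\pi$ on a vector where all the local functionals that exist are non-zero. Away from $p$ this holds by construction. At $\p$ it holds because the vector is a bump function on $\mathbb P^1(F_\p)\cong T(F_\p)$. At $\pb$ the local factor is the usual Gauss sum or modified Euler factor, which is non-zero because the unit root has complex absolute value $\sqrt p$.

\subsection{Derivatives of toric periods}\label{ss:branch}
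Since $X_\p\nmid\Delta$, we can choose a branch $R/(\Delta)\to L[[t]]$ on which $X_\p\ne0$. The weight at $\p$ and the eigenvalue of $U_\p$ define a character $F_\p^\times\to L[[t]]^\times$. Divide it by its value at $t=0$, which is unramified of order at most two, and call the result $\mu$. Write
\[
\mu=1+t^k\lambda+O(t^{k+1}),\qquad k\ge1,\quad 0\ne\lambda\in\Hom(F_\p^\times,L).
\]
We do not need the family to be smooth, nor do we need $k=1$.

\begin{proposition}\label{prop:derivative}
We have $\lambda(q)=0$. If $\chi$ is unramified at $\p$, there is $\kappa_\chi\in\Qb^\times$ such that
\[
\theta(\chi)=\kappa_\chi\,(\lambda\circ\N)(J_\chi)\,t^k+O(t^{k+1}),
\]
and, for every $\psi\in\Hom(\cG,L)$ with $\psi^\sigma=-\psi$,
\[
\theta(\chi\exp(s\psi))|_{t=0}=\kappa_\chi\,\psi_\p(J_\chi)\,s+O(s^2).
\]
\end{proposition}

\begin{proof}
Work modulo a large power of $t$. For cusps $r,r'$ and $g\in G(\A_f)$, the path $\{r,r'\}\times g$ defines a Borel--Moore class at every level. Let $\varphi(r,r';g)$ be its image on the branch. This function is bounded, uniformly continuous and $G(F)$-invariant, and it is an eigenfunction of all the operators above.

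Let $\Phi$ be a continuous function on $G(F_\p)^+$ with $\Phi\bigl(g\left(\begin{smallmatrix}a&0\\c&1\end{smallmatrix}\right)\bigr)=\mu(a)^{-1}\Phi(g)$. For even $m$ consider
\[
\sum_u\Phi(u\,d(p^m))\,\varphi(r,r';u\,d(p^m)g^\p),
\]
where $u$ runs over $G(\cO_{F,\p})$ modulo the matrices that are lower triangular modulo $p^m$. By the $U_\p$-relation these Riemann sums converge, and the limit $\int\Phi\,d\varphi(r,r';g^\p)$ is $G(F)^+$-equivariant. At $t=0$ it is integration against $m_f$, where $f$ is the $\pb$-stabilised newform.

Cut each closed geodesic of $\bc(p^m)$ into translates of one segment from $r$ to $\varepsilon r$. This shows that $\theta(\chi\nu)$ is a sum of the shape \eqref{eq:SH}, combined with a Riemann sum at $\pb$, in which $I_f^\lambda(\tau_0)$ is replaced by
\[
\int\Phi_{\tau_0}(g)\,\nu_\p(\ell_{\tau_0}(ge_2))\,d\varphi,\qquad\text{where}\quad
\Phi_\tau(g)=\mu\left(\frac{\N\ell_\tau(ge_2)}{\det(\ell_\tau\circ g)}\right).
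\]
Indeed, this integrand is the function of the required type that equals $\nu_\p$ on $T(F_\p)$. Setting $t=0$ and differentiating in $\nu$ gives the second formula. The constant $\kappa_\chi$ is a non-zero algebraic multiple of the value of $\ell_\chi$ on our test vector.

For the first formula, note that modulo $t^k$ the function $\Phi_\tau$ is the constant $1$. Suppose that $\int1\,d\varphi$ were non-zero modulo $t^k$. Its leading coefficient would be a bounded eigensymbol that is ordinary of trivial weight at $\pb$, hence classical. It would have the eigenvalues of $\pi$ and level prime to $\p$, which is impossible. So we can define
\[
I(\tau)=\Bigl(t^{-k}\int\Phi_\tau\,d\varphi\Bigr)\Big|_{t=0},
\]
and this is classical at $\pb$ for the same reason. Modulo $t^{k+1}$, the difference $\Phi_{\tau_2}-\Phi_{\tau_1}$ equals $t^k\lambda(\N(\ell_{\tau_2}/\ell_{\tau_1}))$ plus $t^k$ times a constant. Therefore $I$ is the semidefinite integral for $\lambda\circ\N$. This proves both $\lambda(q)=0$ and the first formula.
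\end{proof}

\section{$p$-adic $L$-functions}\label{sec:Lp}

\begin{lemma}\label{lem:local}
The map $\psi\mapsto\psi_\p$ is a $\sigma$-equivariant isomorphism $\Hom(\cG,L)\to\Hom(K_\p^\times,L)$.
\end{lemma}

\begin{proof}
Both spaces have dimension three. Suppose that $\psi_\p=0$. Then $\psi$ is determined by a linear form on the plane $\cO_{K,\pb}^\times\widehat\otimes L$. This form kills a unit of $K$ of infinite order, and it kills a generator in $F$ of a power of $\p$. These two elements span the two eigenlines of $\sigma$, so $\psi=0$.
\end{proof}

We put $L_p(E/K,\chi\Psi)=\bL(\chi\Psi)\bmod\mathfrak m$. This is the usual construction by modular symbols \cite{Hid94b,Dep16,BW19}. For $\Psi$ of finite order it equals $L(E/K,\chi\Psi,1)$, divided by a period of $\Pi$ and multiplied by a Gauss sum and modified Euler factors at $p$. These factors vanish only when $(\chi\Psi)_\p=1$.

The complex functional equation gives
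\begin{equation}\label{eq:FE}
L_p(E/K,\chi\Psi^{-\sigma})=w(\Psi)\,L_p(E/K,\chi\Psi),
\end{equation}
where $w$ is a constant times an element of $\cG$. At a ring class character $\nu$ that is sufficiently ramified at $\p$, the value $w(\nu)$ is the root number of $L(E/K,\chi\nu,s)$, which is $+1$. Hence $w(1)=1$.

The next statement uses the first part of Theorem \ref{thm:family}. It is not needed in the proof of that theorem.

\begin{proposition}\label{prop:exceptional}
Let $\chi$ be unramified at $\p$, and let $\Psi:\cG\to1+tL[[t]]$ be a continuous character with $\Psi_\p=(\mu\circ\N)^{\pm1}$. Then $\bL(\chi\Psi)=0$ on the branch of \S\ref{ss:branch}.
\end{proposition}

\begin{proof}
Work modulo a power of $t$, clear denominators, and reduce modulo a power of $p$. All characters become locally constant, and we may use cycles of level $\Gamma_0(p^n)$ with coefficients twisted by the weight. For $g\in G'(F_\p)$ let $1_g$ be the twisted characteristic function of its coset, so that $1_{gd(u)}=\mu(\N u)1_g$ for units $u$. Put $\langle g\rangle=\sum_{i\in\Z}\Psi_\p(p^i)1_{d(p^i)g}$.

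Suppose that $\Psi_\p=(\mu\circ\N)^{-1}$. Then $\langle1\rangle$ is $(A,\Psi_\p)$-equivariant, so it defines a cycle. We have
\[
U_\p'^m\langle1\rangle=\sum_{x\bmod p^m}\langle n(x)d(p^m)\rangle
=[n(1)d(p^m)]+\Psi_\p(p)^{-1}U_\p'^{m-1}\langle1\rangle .
\]
The first term collects the units $x$, by $n(x)=d(x)n(1)d(x)^{-1}$, and the second collects the non-units. On the branch $U'_\p$ acts by $\mu(p^2)=\Psi_\p(p)^{-1}$. So $[n(1)d(p^m)]$ has image zero.

This argument allows any test functions away from $\p$. The Weyl element $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ preserves the flat and inverts the character. It also preserves the coset of $n(1)d(p^m)$, up to $d(-1)$ on the right. The other sign follows.
\end{proof}

\section{Linking numbers and a Waldspurger formula in families}

Throughout this section $\chi$ is any ring class character and $n$ is large.

\subsection{The dual cycles}
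Let $\bc^*$ be the toric cycle on $X_n$ for $\chi^{-1}$, with test function $[g_v]$ away from $p$ and $[\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)]$ at $p$. It is the Atkin--Lehner translate of the cycle $\bc(p^n)$ for $\chi^{-1}$.

Let $\mathcal S$ be the variety of non-degenerate binary Hermitian forms for $K/F$, and put $h[g]={}^t\bar g\,h\,g$. At infinity a form $h\in\mathcal S(F)$ is a bilinear pairing between two copies of $\C^2$. Taking orthogonals gives a M\"obius map; let $\HH_h\subset\HH^2$ be its graph, oriented by the first projection. Let $\Phi=\otimes\Phi_v$ be a $U'(n)$-invariant function on $\mathcal S(\A_f)$, compactly supported modulo scalars, with $\Phi(zh)=\eta(z)\Phi(h)$. It defines a Borel--Moore $3$-cycle $\bz$ on $Y_n$, whose pull-back to $\HH^2\times\{g\}$ is
\[
\sum_{h\in\mathcal S(F)/F^\times}\Phi(h[g])\,\HH_h .
\]
For $v\mid p$ we take $\Phi_v$ to be supported on the multiples of the integral forms with
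\[
h_{11}=1,\qquad-\det h\equiv1\pmod{p^n},
\]
and equal to $1$ on these forms. The line spanned by $e_1$ is anisotropic modulo $p$ for them. Hence \emph{$\bz$ does not approach the cusps in $\partial^+$}.

For a chain $B$ put $\bz(B)=\sum_u([u]B\cdot\bz)[u]^{-1}\in\Lambda_n$, and define $\bc^*(B)$ likewise. The pull-back of $\bz$ to level $n+1$ is the sum of the translates of the next $\bz$ by $u\equiv1\bmod p^n$, and the same holds for $\bc^*$. So in the limit we get morphisms $\bz:C'\to\Lambda[3]$ and $\bc^*:C\to\Lambda[2]$.

Let $x$ be a $2$-cycle of $C'_\Pi$. Choose $D\ne0$ in $R$ and $B$ in $C'_\Pi$ with $Dx=\partial B$, and put
\[
\lk(x,\bz)=D^{-1}\bz(B)\in\Frac(R)/R .
\]
This is $R$-linear and depends only on the homology class of $x$. For $x$ in $C'$ we first project to $C'_\Pi$. Define $\lk(x,\bc^*)$ in the same way, using $C_\pi\oplus C_{\pi\otimes\eta}$.

\begin{lemma}\label{lem:Fside}
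There is $u\in R^\times$, independent of $\chi$, such that $\lk(\Theta(\chi),\bc^*)=u\,\theta(\chi)\theta(\chi^{-1})/\Delta$.
\end{lemma}

\begin{proof}
Under the twisted Poincar\'e duality, $\bc^*$ corresponds to $\Theta(\chi^{-1})$. This duality makes $C_\pi=[R\xrightarrow{\Delta}R]$ self-dual. So its linking form is perfect, and is given by $(x,y)\mapsto u_0xy/\Delta$ with $u_0$ a unit.

Multiplication by $\eta\circ\det$ preserves intersection numbers and exchanges $C_\pi$ with $C_{\pi\otimes\eta}$. It multiplies $\bc(p^{2m})$ and $\bc^*$ by the same sign. So the two summands contribute equally, and $u=2u_0$.
\end{proof}

\subsection{Orbital integrals}
The regular double cosets in $T(F)\backslash G(F)/T(F)$ are represented by the elements $1+\beta j$, and are classified by $x=\N\beta\in\N K^\times\setminus\{1\}$. The regular orbits of $A(F)$ on $\mathcal S(F)/F^\times$ are represented by $h_x=\left(\begin{smallmatrix}1&1\\1&x\end{smallmatrix}\right)$ with $x\in F\setminus\{0,1\}$. All their stabilisers are trivial.

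Let $\phi,\phi^*,\phi'$ be the test functions of $\bc,\bc^*,\bs$. At each finite place $v$ put
\[
\Orb_v(x)=\sum_g\phi_v(g)\phi_v^*((1+\beta j)g),\qquad
\Orb'_v(x)=\sum_{g}\phi'_v(g)\Phi_v(h_x[g]),
\]
where $g$ runs over $G(F_v)$, respectively $G'(F_v)$, modulo the level. We set $\Orb_v(x)=0$ if $x$ is not a local norm. The data \emph{match} at $v$ if $\Orb_v=\Orb'_v$ up to a constant sign. The signs that occur below are values of $\chi$ on elements of order two. They do not change when $\chi$ is replaced by $\chi\nu$, and we absorb them into $\bz$.

\emph{Split places $v\nmid p$.} Here $G'(F_v)=G(F_v)^2$ and $\phi'_v=\phi_v\otimes\phi_v^*$. Up to scalars, $\mathcal S(F_v)$ is $G(F_v)$ with its two-sided action. The data match if $\Phi_v$ is the characteristic function of $U_v$. They still match after applying $T_w$ to $\phi'_v$ and $T_v$ to $\phi_v$.

\emph{Inert places where everything is unramified.} Let $\Phi_v$ be supported on the multiples of the unimodular forms, and equal to $1$ on these forms. Then $\Orb'_v(x)=\sum(-1)^{\min(2i,i,v(x))}$, the sum being over those $i\in\Z$ with $2\min(2i,i,v(x))=2i+v(1-x)$. This is $0$ if $v(x)$ is odd or $v(1-x)>0$, and is $1$ otherwise. The same is true of $\Orb_v(x)$.

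\emph{The remaining non-split places $v\nmid p$.} Let $\Sigma$ be a finite set of non-split places containing these. Each of the four spaces of test functions has a non-zero equivariant map to $\pi_v$ or $\Pi_v$, unique up to a scalar (\cite{Wal85}, and \cite{Fli91} for functions supported on split forms). Pairing the images gives numbers $\langle\phi_v,\phi^*_v\rangle$ and $\langle\phi'_v,\Phi_v\rangle$. We use the following local result.

\begin{theorem}[Jacquet \cite{Jac87}, Jacquet--Chen \cite{JC01}]\label{thm:JC}
Suppose that $\Orb_v(x)$ vanishes unless $1-x$ is a norm. Then there is a matching pair $(\tilde\phi'_v,\tilde\Phi_v)$ of some level, with $\tilde\Phi_v$ supported on split forms. For any such pair, $\langle\tilde\phi'_v,\tilde\Phi_v\rangle$ is a non-zero multiple of $\langle\phi_v,\phi_v^*\rangle$.
\end{theorem}

The hypothesis holds because $\eta_v\circ\det$ is trivial on $U_v$, and $\langle\phi_v,\phi_v^*\rangle\ne0$ by the choice of $g_v$. Matching is a linear condition over $\Qb$, so we may take $\tilde\phi'_v$ and $\tilde\Phi_v$ to have algebraic values. Until Lemma \ref{lem:tame} we use these functions and this level on $G'$. We ignore their denominators, which do not depend on $n$.

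\begin{lemma}\label{lem:p}
Let $v\mid p$. After translating $\bc^*$ by a fixed element of $\cO_{F,p}^\times$, the cycles $\bs(y)$ and $\bc(\N y)$ match at $v$. Up to sign, both orbital integrals are the characteristic function of
\[
1-x\in\N(y)(1+p^n\cO_{F,v}).
\]
No other orbit, regular or not, meets the supports.
\end{lemma}

\begin{proof}
Let $m\geq n$ be the valuation of $y$. On $G'$ we sum over $g=d(a)n(1)d(y)$ with $a\in K_v^\times/(1+p^m\cO_{K,v})$. Let $h'$ be the multiple of $h[d(a)n(1)]$ with $h'_{11}=1$. Then $\Phi_v(h[g])\ne0$ exactly when
\[
h'_{12}\equiv0\pmod{p^m},\qquad-\det h'\in\N(y)(1+p^n\cO_{F,v}).
\]
These conditions force all entries of $h$ to be non-zero, so $h$ is regular. For $h=h_x$ the first condition says that $a\equiv-1$ modulo $p^m$. The second is then the stated condition on $x$, and the value is $\chi_v(-1)$.

On $G$ put $y_0=\N y$ and $\delta=\omega-\sigma\omega$. We sum over $g=a\,d(y_0)$, with $a$ in $T(F_v)$ modulo its congruence subgroup of level $y_0$. The term for $\gamma\in G(F_v)$ is non-zero exactly when there is $a'\in K_v^\times$ such that $M=a'^{-1}\gamma a$ satisfies
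\[
M(1)\equiv0\pmod{y_0},\qquad M(\omega)\equiv1\pmod{p^n},\qquad\det M\in-y_0(1+p^n\cO_{F,v}).
\]
Its value is then $\chi_v(a/a')$. Write $M=\alpha'+\beta'j$. The first two conditions say that $\beta'\equiv-\alpha'$ modulo $y_0$ and $\alpha'\delta\equiv1$ modulo $p^n$. So $\gamma$ is regular.

For $\gamma=1+\beta j$ we have $\alpha'=a/a'$, $\beta'/\alpha'=\beta\,\sigma(a)/a$ and $\det M=\N(\alpha')(1-x)$. The third condition becomes $1-x\in\delta^2y_0(1+p^n\cO_{F,v})$. When it holds, Hilbert's Theorem 90 gives exactly one class $a$, with value $\chi_v(\delta)^{-1}=\pm1$. The translation of $\bc^*$ removes the unit $\delta^2$.
\end{proof}

\subsection{Comparison of linking numbers}\label{ss:heat}
Let $\square_1,\square_2$ be the Hodge Laplacians of the two factors of $\HH^2$, and let $\square$ be that of $\HH$. They commute with $d$. A \emph{wave polynomial} is a polynomial in operators $\cos(l\sqrt{\square_i-c})$, with $l$ real and $c\in\{0,1\}$.

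\begin{lemma}\label{lem:aleph}
Let $w=(\alpha)$ be a good prime of $K$, split over $F$, with $\alpha\equiv1$ modulo the level of $Y_n$. There is a polynomial $\aleph$ in $T_w$, whose coefficients are wave polynomials, that kills the constant terms of all differential forms on $Y_n$. Its value at $\square_1=\square_2=0$ is
\[
a_w=\prod_{i=1}^{36}\bigl(\rho_i^2-T_w\rho_i+\#(\cO_K/w)\bigr),
\]
where each $\rho_i$ is a product of conjugates of $\alpha$.
\end{lemma}

\begin{proof}
On constant terms we have $T_w=\mathcal L+\#(\cO_K/w)\mathcal L^{-1}$, where $\mathcal L$ is left translation by $d(\alpha)^{-1}$ at $w$. Constant terms are invariant under the global element $d(\alpha)$, and $\alpha\equiv1$ modulo the level. So $\mathcal L$ is pull-back by $d(\alpha)$ on $\HH^2$. It is a product $\mathcal L_1\mathcal L_2$ over the two factors.

Take one factor, with coordinates $(z,y)$, regard $\alpha$ as a complex number, and put $l=\log|\alpha|$. On functions $f(y)$ we have $\square=1-(y\partial_y-1)^2$. Hence
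\[
\mathcal L_1^2-2|\alpha|\cos(l\sqrt{\square-1})\,\mathcal L_1+|\alpha|^2=0 .
\]
On forms $f(y)\,dz$ we have $\square=-(y\partial_y)^2$. Hence
\[
\mathcal L_1^2-2\alpha\cos(l\sqrt{\square})\,\mathcal L_1+\alpha^2=0,
\]
and the same holds with $\bar\alpha$ on forms $f(y)\,d\bar z$. All translation-invariant forms are obtained from these three types by $d$ and the Hodge star. So $\mathcal L_1$ satisfies a monic sextic whose coefficients are wave polynomials, and whose roots at $\square=0$ are $1,\alpha\bar\alpha,\alpha,\alpha,\bar\alpha,\bar\alpha$. Therefore $\mathcal L$ satisfies a monic polynomial of degree $36$. Let $\aleph$ be its resultant with $X^2-T_wX+\#(\cO_K/w)$.
\end{proof}

\begin{proposition}\label{prop:link}
Let $\bs=\sum_it_i\,\bs(y_i)$ and $\bc=\sum_it_i\,\bc(\N y_i)$, where $t_i\in\TT$ and $\ord_\p y_i\ne\ord_\pb y_i$. Suppose that $\bs=\partial B'$ relative to $\partial^+$, and that $\bc=\partial B$. Let $\mathsf k\in\TT[U'_p]$ annihilate the homology of $X_n$ and of $(Y_n,\partial^+)$. Then, for a suitable universal choice of orientations,
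\[
\bz(a_w\mathsf kB')=\bc^*(a_w\mathsf kB)\qquad\text{in }\Lambda_n .
\]
\end{proposition}

\begin{proof}
We may replace $\mathsf k$ by $[u]\mathsf k$, so it suffices to compare ordinary intersection numbers. We view them in $\C$.

\emph{Step 1: disjointness.} For the parameter $x$, the axes $\gamma_T$ and $(1+\beta j)\gamma_T$ are in the same relative position as $\gamma_1=\{\infty,0\}$ and $\gamma_2=\{1,x\}$. The pair formed by the flat and $\HH_{h_x}$ is isometric to the pair formed by $\gamma_1\times\gamma_2$ and the diagonal. In either case an intersection forces $x$ to be real, hence rational. But Lemma \ref{lem:p} gives $\ord_\p(1-x)\neq\ord_\pb(1-x)$. So $\bc$ is disjoint from $\bc^*$ and $\bs$ is disjoint from $\bz$, and this persists after applying elements of $\TT[U'_p]$. Since $B'$ and $\bz$ also have no cusp in common, the intersection numbers are defined.

\emph{Step 2: the geometric comparison.} Let $\mathcal Q$ be the span of the operators $e^{-u(\square_1+\square_2)}P$, with $u>0$ and $P$ a wave polynomial. Regard chains as currents. For $Q\in\mathcal Q$ and $\mathsf t\in\TT$ put
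\[
\mathcal E(Q,\mathsf t)=\int_\bz Q(\square_1,\square_2)\,\mathsf{tk}B'-\int_{\bc^*}Q(\square,\square)\,\mathsf{tk}B .
\]
By finite propagation speed, the kernels used here decay faster than any exponential of the distance. The cycle $\bz$ leaves the support of $\mathsf{tk}B'$ at linear speed as it enters a cusp. So the integrals converge absolutely, they can be unfolded, and Stokes' theorem applies on $\bz$.

We claim that $\mathcal E(Q,\mathsf t)=0$ if $Q(0,0)=0$. Write $Q(\xi,\xi)=\xi\,r(\xi)$; the kernel of $r$ has the same decay. The current of the diagonal in $\HH^2$ is the kernel of the identity operator, so $\square_1\bz=\square_2\bz$. Moreover $\square_1=dd_1^*+d_1^*d$. Hence, up to universal signs, the two terms of $\mathcal E$ are
\[
\int_\bz d_1^*\,r\bigl(\tfrac12(\square_1+\square_2)\bigr)\,\mathsf{tk}\,\bs\qquad\text{and}\qquad\int_{\bc^*}d^*r(\square)\,\mathsf{tk}\,\bc .
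\]
Unfold both. Only regular orbits occur, by Lemma \ref{lem:p}. By Step 1 the archimedean integral attached to $x$ is in both cases
\[
\mathcal I(x)=\int_{\gamma_2}d^*r(\square)\gamma_1 .
\]
So the two terms are $\sum_x\mathcal I(x)\prod_v\Orb'_v(x)$ and $\sum_x\mathcal I(x)\prod_v\Orb_v(x)$, extended linearly in the test functions. In the second sum we have used that an element of $F$ which is everywhere a local norm is a norm. The sums are equal because the data match. This proves the claim.

It follows that $\mathcal E(Q,\mathsf t)=Q(0,0)\,\mathcal E(e^{-u(\square_1+\square_2)},\mathsf t)$ for all $Q$ and all $u>0$. Letting $u\to0$ gives
\begin{equation}\label{eq:E}
\mathcal E(Q,\mathsf t)=Q(0,0)\,\bigl(\mathsf{tk}B'\cdot\bz-\mathsf{tk}B\cdot\bc^*\bigr).
\end{equation}

\emph{Step 3: large time.} Apply \eqref{eq:E} to each monomial of $e^{-u(\square_1+\square_2)}\aleph$. The difference that we want to compute equals
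\[
\int_\bz e^{-u(\square_1+\square_2)}\aleph\,\mathsf kB'-\int_{\bc^*}e^{-2u\square}\aleph\,\mathsf kB
\]
for every $u>0$. The form $e^{-u(\square_1+\square_2)}\aleph B'$ has uniform moderate growth and no constant terms. So it lies in the cuspidal spectrum, and as $u\to\infty$ it converges, among rapidly decreasing forms, to a harmonic cusp form. The form $e^{-2u\square}\aleph B$ is square integrable, since $B$ is compact. It converges, uniformly on compact sets, to a square integrable harmonic $1$-form, and such a form is cuspidal. Harmonic cusp forms inject into homology, so $\mathsf k$ kills both limits. The difference is therefore zero.
\end{proof}

\subsection{Passage to the limit}

\begin{proposition}\label{prop:limit}
For all $\mathsf t\in\TT$ and $i\ge1$ we have
\[
\lk(\mathsf tU_\p'^iS(\chi),\bz)=\lk(\mathsf tU_\p^{2i}\Theta(\chi),\bc^*).
\]
\end{proposition}

\begin{proof}
Let $\mathbf T$ be the image of $\TT$ in the derived endomorphisms of $C\oplus C'$. It is finite over $\Lambda$. The summand at the eigensystem of $\Pi$ is torsion, at any tame level, by the proof of Proposition \ref{prop:hida}. So there are $D\in\Lambda$, non-zero in $R$, and $\mathsf e\in\TT$, non-zero at $\Pi$, with $D\mathsf e=0$ in $\mathbf T$.

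Choose cycles $x'$ and $x$ representing $\mathsf eU_\p'^iS(\chi)$ and $\mathsf eU_\p^{2i}\Theta(\chi)$. Choose chains with $\partial B'_\infty=Dx'$ and $\partial B_\infty=Dx$. For $a\in\mathbf T$ put
\[
\mathcal D(a)=\bz(a\mathsf eB'_\infty)-\bc^*(a\mathsf eB_\infty)\in\Lambda/D\Lambda .
\]

Fix $n$. Choose $P\in\cO[U'_p]$ that acts as $U_p'^{-n}e_{\rm ord}$ on the homology of both spaces at level $n$. The cycles $\mathsf ePU_\p'^i\,\bs(p^n)$ and $\mathsf ePU_\p^{2i}\,\bc(p^{2n})$ represent $x'$ and $x$ at that level. Multiplied by $D$, they bound chains $B'$ and $B$. Proposition \ref{prop:link} applies to these chains, with $\mathsf k=aD\mathsf eU_p'^nP$ for any $a\in\TT$.

The ordinary part of $B'$ differs from the image of $B'_\infty$ by a cycle plus $D$ times a chain. The same holds for $B$. Since $\mathsf k$ kills the class of the cycle, we get
\begin{equation}\label{eq:leveln}
D\cdot\mathcal D(a\,a_w)=0\qquad\text{in }\Lambda_n/D^2\Lambda_n .
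\end{equation}

The curve $E$ has no complex multiplication, as it has a place of multiplicative reduction. By Serre's open image theorem there is $g$ in the commutator subgroup of $\mathrm{Gal}(\overline K/K)$ whose trace $b$ on $V_p(E)$ is not $2$. By Chebotarev's theorem we can choose $w=w_n$ as in Lemma \ref{lem:aleph}, with Frobenius tending to $g$. Then the $\rho_i$ and $\#(\cO_K/w)$ tend to $1$ $p$-adically. Since $\mathbf T$ is compact, the $a_{w_n}$ have a limit point $a_\infty\in\mathbf T$. Its value at $\Pi$ is $(2-b)^{36}\ne0$.

By \eqref{eq:leveln} we have $D\cdot\mathcal D(aa_\infty)=0$ in $\Lambda/D^2\Lambda$. Hence $\mathcal D(aa_\infty)=0$ in $R/DR$, and by linearity this holds for all $a\in\mathbf T\otimes R$. Now take $a=\mathsf t(a_\infty\mathsf e^2)^{-1}$ in the local factor of $\mathbf T\otimes R$ at $\Pi$, and divide by $D$.
\end{proof}

We now return to the newform level on $G'$. For $v\in\Sigma$ fix a spherical function $\Phi_{0,v}$, supported on split forms, with non-zero image in $\Pi_v$. It does not depend on $\chi$. Let $\bz_0$ be the resulting cycle, and let $\mathcal Z\in\Frac(R)/R$ be the value of $\lk(\,\cdot\,,\bz_0)$ on the generator of $R/I$. Thus $I\mathcal Z=0$.

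\begin{lemma}\label{lem:tame}
The linking number formed with $(\tilde\phi'_v,\tilde\Phi_v)_{v\in\Sigma}$ equals $b_\chi\bL(\chi)\mathcal Z$, where $b_\chi\in R^\times$ and $b_\chi(0)\in\Qb^\times$. One can take $b_\chi$ to depend only on the $\chi_v$ with $v\in\Sigma$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the Hecke algebra of $\prod_{v\in\Sigma}G'(F_v)$, with spherical idempotent $e_0$. After multiplication by the volume of the level, the linking number is an invariant bilinear form $\mathcal B(\phi',\Phi)$ in the test functions at $\Sigma$. Write $S(\phi')$ for the class in $M=H_2(C'_\Pi)$ attached to $\phi'$, and $\phi'_0$ for the spherical function of \S\ref{ss:cycles}.

Since $2$ is the lowest degree, $M/\mathfrak mM$ is the space of vectors of the given level in $\Pi_\Sigma$. As $\Pi_\Sigma$ is irreducible and spherical, some $h\in\mathcal He_0\mathcal H$ of that level acts on this space as the identity. By Cayley--Hamilton, a polynomial in $h$ over $R$ without constant term acts as the identity on $M$. Write it as $\sum r_ih_ie_0h'_i$ with $r_i\in R$. Then
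\[
\mathcal B(\tilde\phi',\tilde\Phi)=\sum_ir_i\,\mathcal B(e_0h'_i\tilde\phi',\,e_0h_i^\vee\tilde\Phi).
\]

Let $V$ be either of the two spaces of spherical test functions. Its Hecke coinvariants at $\Pi_\Sigma$ form a line, by local multiplicity one and because the universal spherical module with these eigenvalues is $\Pi_\Sigma$. It is finitely generated over the spherical Hecke algebra, because at each place the quotient of the Bruhat--Tits tree by the relevant subgroup is a finite graph with finitely many rays attached. So, after localisation at $\Pi_\Sigma$, it is generated by $\phi'_0$, respectively $\Phi_0$. The spherical Hecke algebra acts on $R/I$ through $R$. Hence
\[
\mathcal B(\tilde\phi',\tilde\Phi)=b\,\mathcal B(\phi'_0,\Phi_0)
\]
for some $b\in R$ that depends only on the data at $\Sigma$. The same computation inside $\Pi_\Sigma$ gives $b(0)=\langle\tilde\phi',\tilde\Phi\rangle/\langle\phi'_0,\Phi_0\rangle$. This number is algebraic, and it is non-zero by Theorem \ref{thm:JC}.
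\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
By Proposition \ref{prop:NV} there is a ring class character $\chi_0$ whose toric period on $\pi$ is non-zero. Then $\theta(\chi_0)$ and $\theta(\chi_0^{-1})$ are units. By Waldspurger's theorem \cite{Wal85} we have $L(E/K,\chi_0,1)\ne0$. So $\chi_0$ is ramified at $\p$, and $\bL(\chi_0)$ is a unit as well.

Choose $\Sigma$ to serve for both $\chi$ and $\chi_0$. Combine Lemma \ref{lem:Fside}, Proposition \ref{prop:limit} and Lemma \ref{lem:tame}. For $\xi=\chi_0$ and for $\xi=\chi\nu$ we obtain
\begin{equation}\label{eq:master}
\mathsf tU_\p'^i\,b_\xi\,\bL(\xi)\,\mathcal Z=\mathsf tU_\p^{2i}\,u\,\theta(\xi)\theta(\xi^{-1})/\Delta\qquad\text{in }\Frac(R)/R .
\end{equation}
The operators act through $R/I$ on the left and through $R/(\Delta)$ on the right.

Taking $\xi=\chi_0$ shows that $\mathcal Z$ is a unit times $1/\Delta$. Since $I\mathcal Z=0$, this gives $I\subset(\Delta)$. Varying $\mathsf t$ and $i$ shows that $R/I\to R/(\Delta)$ is compatible with $\TT$ and sends $U'_\p$ to $U_\p^2$.

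A ring class character $\nu$ of $\cG$ is unramified at $v\in\Sigma$ and has odd order, so $\nu_v=1$. Hence $b_{\chi\nu}=b_\chi$. Dividing \eqref{eq:master} for $\chi\nu$ by \eqref{eq:master} for $\chi_0$ gives the formula of the theorem, with
\[
c_\chi=\frac{b_{\chi_0}\,\bL(\chi_0)}{b_\chi\,\theta(\chi_0)\theta(\chi_0^{-1})}.
\]
Each factor has a non-zero algebraic constant term.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:local} there is a $\sigma$-invariant $\psi^+$ with $\psi^+_\p=\lambda\circ\N$. Let $\psi^-$ span the anti-invariant line. By Proposition \ref{prop:derivative}, these two elements span the plane $\psi_\p(q)=0$. Put
\[
c=c_\chi(0)\,\kappa_\chi\kappa_{\chi^{-1}}\in\Qb^\times,\qquad
\mathcal J(\psi)=\psi_\p(J_\chi)\,\psi_\p(J_{\chi^{-1}}).
\]
Let $Q(\psi)$ be the quadratic term of $L_p(E/K,\chi\exp\psi)$. We show that $Q=-c\mathcal J$ on this plane.

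\emph{The direction $\psi^-$.} Modulo $\mathfrak m$, Theorem \ref{thm:family} is an identity of bounded power series in $\nu$. By Proposition \ref{prop:derivative},
\[
L_p(E/K,\chi\exp(s\psi^-))=-c\,\mathcal J(\psi^-)s^2+O(s^3).
\]
In particular the constant term of $L_p$ vanishes, and so does its linear term in the direction $\psi^-$. By \eqref{eq:FE} the linear term also vanishes in the $\sigma$-invariant directions. So the order of vanishing is at least two.

\emph{The mixed term.} By \eqref{eq:FE} again, $Q$ is invariant under $\psi\mapsto-\psi^\sigma$. So is $\mathcal J$, by \eqref{eq:sigma}. Hence neither has a mixed term in the basis $\psi^+,\psi^-$.

\emph{The direction $\psi^+$.} On the branch, expand $\bL(\chi\exp\psi)$ as a formal power series $\bL(t,\psi)$. By Lemma \ref{lem:local} there is $\psi_t\in\Hom(\cG,L)[[t]]$ whose $\p$-component is $\log(\mu\circ\N)$. It satisfies $\psi_t=t^k\psi^++O(t^{k+1})$. Proposition \ref{prop:exceptional} gives $\bL(t,\psi_t)=\bL(t,-\psi_t)=0$. Adding the two equations cancels the terms of odd degree in $\psi$, and leaves
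\[
\bL(t,0)=-Q(\psi^+)\,t^{2k}+O(t^{2k+1}).
\]
On the other hand, Theorem \ref{thm:family} and Proposition \ref{prop:derivative} give
\[
\bL(t,0)=c\,\mathcal J(\psi^+)\,t^{2k}+O(t^{2k+1}).
\]
So $Q(\psi^+)=-c\mathcal J(\psi^+)$, and the theorem holds with $C_\chi=-2c$.
\end{proof}

We now make the hypotheses of Corollary \ref{cor:main} precise. Over $K$ the curve has split multiplicative reduction at $\p$. The extended Selmer and Mordell--Weil groups for $\chi^{\pm1}$ are obtained from the usual ones by adjoining $q_E$. They carry a height pairing $h_\psi$, linear in $\psi$; see \cite{Nek06} and \cite[\S2.1]{Dis20}. Up to signs,
\[
h_\psi(q_E,q_E)=\psi_\p(q_E),\qquad h_\psi(q_E,P)=\psi_\p(P)\ \text{ when }\psi_\p(q_E)=0 .
\]
Let $r$ be the rank of the $\chi$-part of the usual group, and let $\mathrm{Reg}(\psi)=\det h_\psi$, a form of degree $r+1$.

In (i) we use Selmer groups. Near $\Psi=1$ the Selmer complex is given by a square matrix of size $r+1$, which vanishes at $\Psi=1$ and has linear part $h_\psi$ \cite{Nek06}. The hypothesis is that its determinant divides $L_p$.

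In (ii) we use Mordell--Weil groups with $\Qb$-rational bases. The hypothesis is that $L_p$ vanishes to order at least $r+1$, and that its term of degree $r+1$ lies in $\Qb^\times\cdot\mathrm{Reg}$. This is the $\chi$-twist of the conjecture of \cite{Dis20}, taken up to $\Qb^\times$ and with the automorphic period.

\begin{proof}[Proof of Corollary \ref{cor:main}]
We may assume that $J_\chi\ne0$. By Theorem \ref{thm:main} and \eqref{eq:sigma}, $L_p$ vanishes to order exactly two, and $Q$ is non-zero on the plane $\psi_\p(q_E)=0$. Under either hypothesis this excludes $r\ge2$. It also excludes $r=0$, since the leading term would then be divisible by $\psi_\p(q_E)$. So $r=1$.

Let $P$ generate the $\chi$-part. Its image under the Frobenius element of $\mathrm{Gal}(H/F)$ at $\p$ generates the $\chi^{-1}$-part and restricts to $\sigma P$. On the plane we therefore have
\[
\psi_\p(J_\chi)\,\psi_\p(\sigma J_\chi)=c'\,\psi_\p(P)\,\psi_\p(\sigma P),
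\]
with $c'\in L^\times$ in case (i) and $c'\in\Qb^\times$ in case (ii). By unique factorisation, $J_\chi=aP$ or $J_\chi=a\,\sigma P$, where $a^2=c'$. Both assertions follow.
\end{proof}

\section{Concluding Remarks}
\begin{itemize}
\item[(1)] The prime $\pb$ supplies a second weight variable, which forces the weight at $\p$ to move in the family. If $p$ is inert in $F$, the $(+1)$-component of $J_\chi$ lies in a plane, and a one-dimensional family detects only one direction in it. We have not treated that case, nor forms of higher weight.
\item[(2)] Since $L_p(E/K,\chi\Psi)$ and $L_p(E/K,\chi^{-1}\Psi^\sigma)$ interpolate the same values, Theorem \ref{thm:main} does not distinguish $J_\chi$ from $\sigma J_\chi$. This is why Corollary \ref{cor:main} gives the Shimura reciprocity law only up to replacing $\chi$ by $\chi^{-1}$.
\item[(3)] Apart from the equality of periods, what is still needed for the global nature of $J_\chi$ is the upper bound on Selmer groups in Corollary \ref{cor:main}(i).
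\end{itemize}

\appendix
\section{A non-vanishing toric period}

\begin{proposition}\label{prop:NV}
There is a ring class character $\chi_0$ whose toric period is non-zero on the cohomology classes of $\pi$.
\end{proposition}

\begin{proof}
Let $\Omega\ne0$ be a harmonic $1$-form on some $\Gamma(N)\backslash\HH$ that comes from $\pi$, where $\Gamma(N)\subset\mathrm{SL}_2(\cO_F)$. It suffices to find $\gamma\in\Gamma(N)$ whose eigenvalues generate $K$ and on which the period of $\Omega$ is non-zero. Indeed, such a $\gamma$ is $G(F)$-conjugate into $T(F)$. By Fourier inversion on $T(F)\backslash T(\A_f)$, its period is a linear combination of toric periods of a translate of $\Omega$ against ring class characters.

Choose a unit $\varepsilon\equiv1\bmod N^2$ of $K$, of infinite order and norm one. Choose a principal prime $(\varpi)$ of $F$ of degree one, prime to $N$ and to the different $\mathfrak d$, and split in $K$. Let $\mathfrak L$ be a prime of $K$ above it. The closure of $\varepsilon^\Z$ in $\cO_{K,\mathfrak L}^\times$ contains $1+\mathfrak L^i$ for some $i\geq1$.

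Let $c=N\varpi^n$, and let $a\in\cO_F$ satisfy $a\equiv1\bmod N^2\varpi^i$. Choose $m\ne0$ with $\varepsilon^m\equiv a\bmod\mathfrak L^n$, and put $a'=\varepsilon^m+\varepsilon^{-m}-a$. Then $aa'-1=-\N(\varepsilon^m-a)$ is divisible by $Nc$. So there is $\gamma=\left(\begin{smallmatrix}a&*\\c&a'\end{smallmatrix}\right)\in\Gamma(N)$ with eigenvalues $\varepsilon^{\pm m}$. Its period is the modular symbol $M(a)=\int_\infty^{a/c}\Omega$.

We show that some $M(a)$ is non-zero, by an average of the kind used in \cite{LR97}. Put $\mathbf e(x)=\exp(2\pi\sqrt{-1}\Tr_{F/\Q}x)$. Break the path at height $y$, apply $\gamma^{-1}$ to the lower half, and insert the Fourier expansion of $\Omega$. This gives
\[
M(a)=\sum_{0\ne\xi\in(N\mathfrak d)^{-1}}b(\xi)\left\{W(|\xi|y)\,\mathbf e(\xi a/c)-W\Bigl(\frac{|\xi|}{|c|^2y}\Bigr)\mathbf e(-\xi a'/c)\right\}.
\]
Here $W(x)=\int_x^\infty uK_0(4\pi u)\,du$ decays rapidly and $W(0)\neq0$. Hasse's bound gives $b(\xi)\ll|\xi|^{-1+\epsilon}$. Fix $\xi_0$ with $b(\xi_0)\ne0$, and put $Z=|\varpi|^n$ and $y=Z^{-5/4}$. Multiply by $\mathbf e(-\xi_0a/c)$ and average over the allowed classes $a$ modulo $Nc$.

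In the first sum only the $\xi\equiv\xi_0\bmod\varpi^{n-i}$ survive. The term $\xi=\xi_0$ tends to $b(\xi_0)W(0)$ as $n\to\infty$. The other terms lie on a translate of a lattice of spacing $\asymp Z$, and contribute $O(Z^{-3/4+\epsilon})$.

In the second sum $aa'\equiv1\bmod Nc$. So the average is a bounded combination of normalised Kloosterman sums modulo $\varpi^n$, one of whose arguments has bounded valuation. It is therefore $O(Z^{-1})$, uniformly in $\xi$. The range of $\xi$ is effectively $|\xi|\ll Z^{3/4}$, so this sum contributes $O(Z^{-1/4+\epsilon})$.

The average thus tends to $b(\xi_0)W(0)\neq0$.
\end{proof}

\end{document}
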